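\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb}
\usepackage{fullpage}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{problem}[definition]{Problem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}

\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}

\def\field{\mathbb{K}}
\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\proj{\mathbb{P}}
\def\OO{\mathcal{O}}
\def\LL{\mathcal{L}}
\def\EE{\mathcal{E}}
\def\eps{\varepsilon}

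\begin{document}

\title{Seshadri constants of Jacobians\\of genus five and six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Seshadri constant of the Jacobian of a very general complex
curve of genus $5$ and of genus $6$. The values are $\sqrt5$ and $\sqrt6$, so
Lazarsfeld's upper bound is attained and the constants are irrational. For every
non-hyperelliptic curve $C$ of genus $5$ we express the Seshadri constant of the
Jacobian through a nef threshold on $C\times C$.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g\geq2$, let $(J,\theta)$
be its Jacobian, $\N=\{0,1,2,\dots\}$. On $C\times C$ we write $\Delta$ for the
diagonal and $f$ for the sum of the two fibre classes, so that
$f^2=f.\Delta=2$, $\Delta^2=2-2g$.

\begin{definition}
The \textit{Seshadri constant of the Jacobian of $C$} is
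$$\eps(C):=\inf_{\Gamma}\frac{\theta.\Gamma}{\mult_0\Gamma},$$
where $\Gamma$ runs over the irreducible curves in $J$ passing through $0$.
\end{definition}

\begin{remark}
It is convenient to parametrize curves. Let $B$ be a smooth connected projective
curve, let $\gamma:B\to J$ be a morphism, not identically $0$. Put
$$h(\gamma):=\deg\gamma^*\theta,\qquad
\mu(\gamma):=\operatorname{length}\gamma^{-1}(0).$$
If $\gamma$ has degree $n$ onto a curve $\Gamma$, then
$h(\gamma)=n\,\theta.\Gamma$ and $\mu(\gamma)=n\mult_0\Gamma$.
\end{remark}

These numbers can be studied on the surface $C\times B$. Let $\LL$ be a line bundle
having degree $e$ on the curves $C\times\{s\}$ and degree $\xi$ on the curves
$\{p\}\times B$, and let $\gamma:B\to\Pic^e(C)\cong J$ be the induced map. The
K\"unneth decomposition of the Poincar\'e class (see \cite[VIII.2]{ACGH}) gives
\begin{equation}\label{square}
\LL^2=2e\xi-2\deg\gamma^*\theta.
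\end{equation}
For morphisms $x,y:B\to C$ the intersection number of their graphs is
$$\langle x,y\rangle:=\deg(x,y)^*\OO(\Delta).$$
In particular $\langle x,x\rangle=(2-2g)\deg x$.

\begin{definition}
Define the \textit{nef threshold} $\tau(C)$ and the number $\sigma(C)$ by
$$\tau(C):=\min\{t\in\R\mid (t+1)f-\Delta\textrm{ is nef}\},\qquad
\sigma(C):=1+\frac{g-1}{\tau(C)+1}.$$
\end{definition}

Thus for all $x,y:B\to C$ we have
\begin{equation}\label{nef}
\langle x,y\rangle\leq(\tau(C)+1)(\deg x+\deg y).
\end{equation}
The next statement is due to Lazarsfeld \cite{Laz}.

\begin{proposition}\label{upper}
We have $\tau(C)\geq\sqrt g$ and $\eps(C)\leq\sigma(C)\leq\sqrt g$.
\end{proposition}

\begin{proof}
The class $(t+1)f-\Delta$ has square $2(t^2-g)$ and its product with $f$ is $2t$.
Hence $\tau(C)\geq\sqrt g$, and $\sigma(C)\leq\sqrt g$. We may assume that
$\eps:=\eps(C)>1$. For $x\neq y$ formula \eqref{square} gives
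$$(g-1)(\deg x+\deg y)+\langle x,y\rangle=h(x-y)\geq\eps\,\mu(x-y)
\geq\eps\langle x,y\rangle.$$
Since also $\langle x,x\rangle\leq0$, the class $\frac{g-1}{\eps-1}f-\Delta$ is nef.
This means that $\eps\leq\sigma(C)$.
\end{proof}

\section{Lazarsfeld's bound}

Proposition \ref{upper} leads to the following question.

\begin{problem}\label{prob}
Let $C$ be a very general curve of genus $g\geq4$. Is $\eps(C)=\sqrt g$?
\end{problem}

The constant equals $4/3$ in genus $2$ (see \cite{Ste}). For non-hyperelliptic
curves it equals $12/7$ in genus $3$ (see \cite{BS}), it equals $2$ in genus $4$,
and it is at least $2$ in every higher genus (see \cite{Deb,Kon}). Genus $5$ is the
first one in which a positive answer forces an irrational value. For irrational
Seshadri constants on rational surfaces see \cite{LU}.

A positive answer requires that $\tau(C)=\sqrt g$. Kouvidakis \cite{Kou} proved
this equality when $g$ is a square. For $g\geq9$ it follows by \cite{CK,Ros} from
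Nagata's conjecture, proved in \cite{OAI}. That argument does not apply to $g=5$ and
$g=6$, where Bastianelli \cite{Bas1,Bas2} obtained $\tau(C)\leq9/4$ and
$\tau(C)\leq32/13$, respectively. Moreover, $\tau(C)$ by definition only sees the
curves on the surface $C-C\subset J$, while $\eps(C)$ involves all curves in $J$.

We solve Problem \ref{prob} for $g=5$ and $g=6$ (Corollary \ref{cor5} and Theorem
\ref{thm6}).

\begin{theorem}\label{main}
If $C$ is a very general curve of genus $g\in\{5,6\}$, then $\eps(C)=\sqrt g$.
\end{theorem}

Sections \ref{sdiag} and \ref{stau} supply the value of $\tau(C)$, by solving an
interpolation problem on the cone over a curve of genus $2$. In Section \ref{sdiff}
we show that $\tau(C)$ also controls, with no loss, the curves in the higher
difference varieties. The remaining curves of $J$ are treated in Sections
\ref{sfive} and \ref{ssix}. This last step depends on the genus, and we do not
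settle Problem \ref{prob} for $g\geq7$.

\section{Triangular diagrams}\label{sdiag}

We will attach to each group of base points a diagram of exponents, and test each
diagram on a line. Splitting an interpolation problem into such monomial problems is
the principle of the reduction method of Dumnicki and Jarnicki \cite{DJ}. Triangles
with irrational slopes, coming from a degenerating elliptic curve, were used in
\cite{OAI} (see also \cite{Ito}), and Bruce \cite{Bru} obtained them from slopes on a
cycle. We have two different multiplicities, so we use a graph with two loops.

\begin{definition}
Let $r\geq1$ be an integer, $0<\lambda<1$, $k\in\N$. Define the diagram
$$T_k(r,\lambda):=\{(n,j)\in\Z^2\mid 0\leq j\leq k,\
r\lambda(1-\lambda)j\leq n\leq r\lambda j\}.$$
\end{definition}

\begin{lemma}\label{triangle}
Let $G=\sum c_{n,j}Z^nY^j$ be a nonzero complex polynomial with exponents in
$T_k(r,\lambda)$. If $G$ has multiplicity at least $m$ at each of the points
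$(1,1),(2,1),\dots,(r,1)$, then $m\leq\lambda k$.
\end{lemma}

\begin{proof}
Write $G=(Y-1)^cH$ with $H(Z,1)\neq0$. Suppose that $Z^n$ occurs in $H(Z,1)$. The
coefficient of $Z^n$ in $G$ is a nonzero polynomial in $Y$ divisible by $(Y-1)^c$.
Hence $T_k(r,\lambda)$ contains points $(n,j)$, $(n,j')$ with $j'\geq j+c$, and
$$r\lambda(1-\lambda)(j+c)\leq n\leq r\lambda j\leq r\lambda(k-c).$$
The first two inequalities give $\lambda(j+c)\geq c$. Therefore
$$r(1-\lambda)c\leq n\leq r\lambda(k-c).$$
This interval has length $r(\lambda k-c)$. So $c\leq\lambda k$, and $H(Z,1)$ has at
most $r(\lambda k-c)$ nonzero roots, counted with multiplicities. If $m>c$, then
$1,\dots,r$ are roots of multiplicity at least $m-c$, and $m-c\leq\lambda k-c$.
\end{proof}

Until the end of Section \ref{stau} let $g\in\{5,6\}$ and
$$r:=g-2,\qquad b:=\frac1{\sqrt g-1},\qquad a:=1-b.$$
A direct computation gives
\begin{equation}\label{volume}
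a^2+rb^2=2.
\end{equation}

\begin{definition}
Let $X$ be a smooth curve of genus $2$ with a holomorphic form $\omega$ having two
distinct zeros $\infty_+,\infty_-$. Put $X^\circ:=X\setminus\{\infty_+,\infty_-\}$.
For $k\in\N$ define the space of functions on $X^\circ\times\C^*$
$$V_k:=\bigg\{\sum_{j=0}^kf_jy^j\ \Big|\
f_j\in H^0\big(X,\OO(j\infty_++j\infty_-)\big)\bigg\},$$
where $y$ is the coordinate on $\C^*$.
\end{definition}

\begin{theorem}\label{cone}
There exist $X$, $\omega$ and distinct points $p_0,\dots,p_r\in X^\circ\times\C^*$
such that, for every $k\in\N$, no nonzero element of $V_k$ has multiplicity greater
than $ak$ at $p_0$ and greater than $bk$ at each of $p_1,\dots,p_r$.
\end{theorem}

\begin{proof}
Let $\field=\C((t^\R))$ be the field of Hahn series, with valuation $\val$. It is
complete, algebraically closed and of the cardinality of the continuum. So it is
isomorphic to $\C$ as an abstract field, and it is enough to find $X$, $\omega$ and
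the points over $\field$.

\textit{Step 1. A function on a graph.}
Put
$$(\alpha_1,\beta_1):=(ab,a),\qquad
(\alpha_2,\beta_2):=\begin{cases}(3ab-2,\ 3b-2),&g=5,\\(1-4b,\ 1-4ab),&g=6,\end{cases}$$
and $\beta_3:=1-\beta_1-\beta_2$. The approximate values are
$$\begin{array}{c|ccccc}
g&\alpha_1&\beta_1&\alpha_2&\beta_2&\beta_3\\ \hline
5&0.155&0.191&-1.536&0.427&0.382\\
6&0.214&0.310&-1.760&0.144&0.546
\end{array}$$
Thus $\beta_1,\beta_2,\beta_3>0$, and $\rho_i:=(1-\alpha_i)/\beta_i>0$ for $i=1,2$.
Moreover $\beta_1-\alpha_1=a^2$ and $\beta_2-\alpha_2=rb^2$.

Let $\Sigma$ be the metric graph with two vertices $O,O'$ joined by three edges
$e_1,e_2,e_3$ of lengths
$$\ell_1:=\rho_1+1,\qquad\ell_2:=\rho_2+1,\qquad\ell_3:=1/\beta_3.$$
We parametrize each edge by arc length from $O$. For $i=1,2$ let $S_i\in e_i$ be the
point with parameter $\rho_i$. Define $\psi:\Sigma\to\R$ by $\psi(O)=0$ and the
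following slopes: $\beta_i$ on $e_i$ before $S_i$, $\alpha_i$ on $e_i$ after $S_i$, and
$\beta_3$ on $e_3$. The increment along each edge equals $1$, so $\psi$ is well
defined and continuous. The sum of its outgoing slopes at $O$ is $1$. At $O'$ this
sum is $-\alpha_1-\alpha_2-\beta_3=a^2+rb^2-1=1$, by \eqref{volume}. At every other
point different from $S_1,S_2$ it is $0$.

\textit{Step 2. The curve.}
Let $X$ be the smooth projective curve over $\field$ given by
$$w^2=\prod_{i=1}^3\big((u-i)^2-t^{\ell_i}\big),\qquad\omega:=\frac{du}w.$$
The zeros of $\omega$ are the two points at infinity. The reduction of $X$ consists of
the two smooth rational curves $w=\pm\prod_i(u-i)$, and each of them contains the
reduction of one of $\infty_\pm$. They meet in three nodes, and at the $i$-th node the
model has an equation $zz'=t^{\ell_i}$. Hence the skeleton of $X$ is $\Sigma$. The
points reducing to the $i$-th node form an open annulus $0<\val z_i<\ell_i$, where
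the coordinate $z_i$ is chosen so that $\val z_i$ is the parameter on $e_i$.

A nonzero $f\in H^0(X,\OO(j\infty_++j\infty_-))$ has a Laurent expansion
$\sum_nc_nz_i^n$ on each annulus. On $e_i$ put
$$\varphi_f(\rho):=\min_n(\val c_n+n\rho).$$
We use the slope formula \cite[Theorem 5.15]{BPR}: $\varphi_f$ extends to a continuous
piecewise affine function on $\Sigma$, and the sum of its outgoing slopes at a point
equals the number of poles minus the number of zeros of $f$ retracting to that
point. So this sum is at most $j$ at $O$ and at $O'$, and at most $0$ elsewhere.

It follows that the outgoing slopes of $\varphi_f-j\psi$ have a non-positive sum at
every point different from $S_1,S_2$. If the minimum of $\varphi_f-j\psi$ is attained
at such a point, then the function is constant near it. As $\Sigma$ is connected, we
get
\begin{equation}\label{minimum}
\varphi_f-j\psi\textrm{ attains its minimum at }S_1\textrm{ or at }S_2.
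\end{equation}
Suppose that it is attained at $S_i$. Then the slope of $\varphi_f$ just before $S_i$
is at most $j\beta_i$, and the slope just after $S_i$ is at least $j\alpha_i$. These
slopes are the largest and the smallest $n$ minimizing $\val c_n+n\rho_i$. Hence
\begin{equation}\label{range}
\val c_n+n\rho_i=\varphi_f(S_i)\quad\Longrightarrow\quad j\alpha_i\leq n\leq j\beta_i.
\end{equation}

\textit{Step 3. The points.}
Introduce coordinates $(Z,Y)$ over the first two annuli by
$$\begin{array}{lll}
z_1=t^{\rho_1}Z,&y=t^{-\psi(S_1)}Y,&\\
z_2=t^{\rho_2}Z,&y=t^{-\psi(S_2)}Z^2Y&\quad\textrm{if }g=5,\\
z_2=t^{\rho_2}Z^{-1},&y=t^{-\psi(S_2)}ZY&\quad\textrm{if }g=6.
\end{array}$$
Let $p_0$ be the point $(Z,Y)=(1,1)$ of the first chart. For $l=1,\dots,r$ let $p_l$
be the point $(l,1)$ of the second chart. A monomial $z_i^ny^j$ with $0\leq j\leq k$,
$j\alpha_i\leq n\leq j\beta_i$ becomes a multiple of a monomial in $Z,Y$. Its exponent
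lies in $T_k(1,a)$ for $i=1$, and in $T_k(r,b)$ for $i=2$.

Take a nonzero $F=\sum f_jy^j\in V_k$. Let $M$ be the least value taken on $\Sigma$ by
the functions $\varphi_{f_j}-j\psi$, $f_j\neq0$. By \eqref{minimum} it is taken at
$S_i$ for some $i\in\{1,2\}$. Expand $t^{-M}F$ in the $i$-th chart. Its coefficients
have non-negative valuations, which tend to infinity, and at least one of them has
valuation zero. So the reduction $G$ of $t^{-M}F$ is a nonzero complex Laurent
polynomial.

If $Y^j$ occurs in $G$, then $\varphi_{f_j}-j\psi$ takes the value $M$ at $S_i$, so
it attains its minimum there. By \eqref{range} the exponents of $G$ lie in $T_k(1,a)$
if $i=1$, and in $T_k(r,b)$ if $i=2$. Reduction commutes with differentiation and
with evaluation at $(l,1)$, so it does not lower the multiplicities at these points.
By Lemma \ref{triangle}, either $\mult_{p_0}F\leq ak$, or $\mult_{p_l}F\leq bk$ for some
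$l\geq1$.
\end{proof}

\section{The nef threshold}\label{stau}

\begin{proposition}\label{abelian}
Let $(A,\Theta)$ be the Jacobian of the curve $X$ from Theorem \ref{cone}. On the
blowing-up of $A$ in very general points $q_0,\dots,q_r$, with exceptional divisors
$E_0,\dots,E_r$, the class
$$N:=\Theta-aE_0-b(E_1+\dots+E_r)$$
is nef.
\end{proposition}

\begin{proof}
We deform $A$ to the normal bundle of $\Theta\cong X$, which is $K_X$ by adjunction.
Let $\vartheta$ be a section of $\OO(\Theta)$ with divisor $\Theta$, and put
$$U:=\{(q,v,c)\mid q\in A,\ 0\neq v\in\OO(\Theta)_q,\ c\in\C,\ \vartheta(q)=cv\}.$$
The function $c:U\to\C$ is a submersion. Its fibre over $c\neq0$ is
$A\setminus\Theta$. Its fibre over $0$ is the complement of the zero section in $K_X$,
and contains $X^\circ\times\C^*$, with $y=\omega/v$.

Fix $k$. Choose a basis of $H^0(A,\OO(k\Theta))$ adapted to the order of vanishing
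along $\Theta$. Its elements have the form $\vartheta^{k-j}s$, with
$s\in H^0(A,\OO(j\Theta))$, $0\leq j\leq k$, and for each $j$ the restrictions
$s|_\Theta$ are linearly independent. Consider the regular functions $s/v^j$ on $U$.
On a fibre with $c\neq0$ they are equal to $c^js/\vartheta^j$, so they form a basis of
$\vartheta^{-k}H^0(A,\OO(k\Theta))$. On the fibre $c=0$ they are linearly independent
elements of $V_k$.

Choose local holomorphic sections of $U\to\C$ through $p_0,\dots,p_r$. Form the matrix
of the fibrewise jets of our functions, of order $\lfloor ak\rfloor$ along the first
section and of order $\lfloor bk\rfloor$ along the others. By Theorem \ref{cone} it
defines an injective map for $c=0$, hence for all small $c$. So for
$(q_0,\dots,q_r)$ in a nonempty Zariski open set, no divisor in $|k\Theta|$ has
multiplicity greater than $ak$ at $q_0$ and greater than $bk$ at $q_1,\dots,q_r$. For
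very general points this holds for all $k$.

It follows that $N$ is not big, since otherwise it would remain big with $a$ and $b$
replaced by slightly larger rational numbers. By \eqref{volume} we have $N^2=0$.
Suppose that $N.G<0$ for a curve $G$. For small $\delta>0$ the class $N-\delta G$ has
positive square and positive product with $\Theta$. So it is big, and then $N$ is big,
a contradiction.
\end{proof}

\begin{definition}
For a smooth curve $D$ and $t\in\R$, let $L_t$ be the class on the symmetric square
$D^{(2)}$ whose pull-back to $D\times D$ is $(t+1)f-\Delta$. We say that $D$ has
\textit{property $P(t,m)$} if $L_t-E_1-\dots-E_m$ is nef on the blowing-up of $D^{(2)}$
in $m$ very general points.
\end{definition}

We will use the following result of Ross \cite[Theorems 1.2 and 1.6]{Ros}.

\begin{theorem}\label{ross}
Let $m\in\N$. If a smooth curve $D$ of genus $n$ has property $P(t,m+1)$ and
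$t>\tau(D)$, then a very general curve of genus $n+1$ has property $P(t,m)$.
\end{theorem}

\begin{corollary}\label{tau}
For a very general curve $C$ of genus $g\in\{5,6\}$ we have
$\tau(C)=\sigma(C)=\sqrt g$.
\end{corollary}

\begin{proof}
The surface $X^{(2)}$ is the blowing-up of $A$ in one point, which after a translation
may be taken to be $q_0$. On $X\times X$ the class $E_0$ pulls back to $2f-\Delta$, the
graph of the hyperelliptic involution, and $\Theta$ pulls back to $3f-\Delta$. Hence
$$\frac1b(\Theta-aE_0)=(\sqrt g-1)\Theta-(\sqrt g-2)E_0=L_{\sqrt g}.$$
By Proposition \ref{abelian}, $X$ has property $P(\sqrt g,g-2)$. Now apply Theorem
\ref{ross} $g-2$ times. This is allowed, because $\tau=2$ for every curve of genus $2$,
and $\tau=9/5$, $\tau=2$ for very general curves of genus $3$, $4$ (see
\cite[Section 2.2]{Ros}). For $g=6$ we also use the value $\tau=\sqrt5$ in genus $5$,
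obtained first. So $C$ has property $P(\sqrt g,0)$, that is $\tau(C)\leq\sqrt g$.
Proposition \ref{upper} gives the equality.
\end{proof}

\section{Curves in difference varieties}\label{sdiff}

In this section the genus $g\geq2$ is arbitrary.

\begin{definition}
The \textit{difference variety} $C_j-C_j\subset J$ is the image of the map
$$\pi_j:C^{(j)}\times C^{(j)}\ni(D,D')\mapsto\OO(D-D')\in J.$$
\end{definition}

\begin{remark}\label{fibre}
If $C$ has no pencil of degree at most $j$, then the Abel--Jacobi map
$C^{(j)}\to\Pic^j(C)$ is a closed embedding. Consequently $\pi_j^{-1}(0)$ is the diagonal
of $C^{(j)}\times C^{(j)}$, as a scheme.
\end{remark}

The following inequality is the link between $C\times C$ and the Jacobian.

\begin{theorem}\label{diff}
Let $1\leq j\leq\sigma(C)$, and assume that $C$ has no pencil of degree at most $j$.
Then for every irreducible curve $\Gamma\subset C_j-C_j$ we have
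$$\theta.\Gamma\geq\sigma(C)\mult_0\Gamma.$$
\end{theorem}

\begin{proof}
Write $\tau=\tau(C)$, $\sigma=\sigma(C)$. We may assume that $j$ is the least integer
with $\Gamma\subset C_j-C_j$. Choose a smooth connected projective curve $B$ and maps
$x_1,\dots,x_j,y_1,\dots,y_j:B\to C$ such that $\gamma:=\sum x_i-\sum y_i$ maps $B$ onto
$\Gamma$. By minimality $x_i\neq y_l$ for all $i,l$. Let $D,D'\subset C\times B$ be the
sums of the graphs of the $x_i$ and of the $y_i$, respectively. Put
$$d:=\sum_i(\deg x_i+\deg y_i),\qquad S:=\sum_{i,l}\langle x_i,y_l\rangle,\qquad
S':=\sum_{i<l}\big(\langle x_i,x_l\rangle+\langle y_i,y_l\rangle\big).$$
Formula \eqref{square} applied to $\OO(D-D')$ gives
$$h(\gamma)=(g-1)d+S-S'.$$
Summing \eqref{nef} over the pairs of maps we obtain
$$S\leq j(\tau+1)d,\qquad S'\leq(j-1)(\tau+1)d.$$
Since $g-1=(\sigma-1)(\tau+1)$ and $\sigma\geq j$, it follows that
$$h(\gamma)\geq(\sigma-j)(\tau+1)d+S\geq\frac{\sigma-j}jS+S=\frac\sigma jS.$$

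It remains to see that $S\geq j\mu(\gamma)$. Suppose that $s\in B$ occurs in
$\gamma^{-1}(0)$ with multiplicity $k$, and regard $ks$ as a subscheme of $B$. By Remark
\ref{fibre}, the divisors $D$ and $D'$ have the same restriction to $C\times ks$. So
over $ks$ the graph of each $x_i$ is contained in $D'$, which means that
$$\sum_l\ord_s(x_i,y_l)^*\Delta\geq k,\qquad i=1,\dots,j.$$
All the divisors $(x_i,y_l)^*\Delta$ are effective. Summing over $i$ and $s$ completes
the proof.
\end{proof}

We will need two standard computations (see \cite[Chapters I, VII, VIII]{ACGH}). By
Poincar\'e's formula, the difference map $C^{(i)}\times C^{(l)}\to\Pic^{i-l}(C)\cong J$,
$i+l\leq g$, sends the fundamental class to
\begin{equation}\label{poincare}
\binom{i+l}{i}\frac{\theta^{g-i-l}}{(g-i-l)!}.
\end{equation}
Next, let $\eta$ be the class of the divisor $p+C^{(j-1)}$ in $C^{(j)}$, and let $T$ be
the tangent bundle of $C^{(j)}$. Then $\eta^{j-i}\theta^i=g!/(g-i)!$ and
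$c(T)=(1+\eta)^{j-g+1}e^{-\theta/(1+\eta)}$. For $j=g-3$ the part of degree $2$ of
$c(T)^{-1}$ is therefore
\begin{equation}\label{segre}
s_2=\eta^2+\eta\theta+\tfrac12\theta^2.
\end{equation}

\section{Jacobians of genus five}\label{sfive}

\begin{theorem}\label{thm5}
For every non-hyperelliptic curve $C$ of genus $5$ we have
$$\eps(C)=\sigma(C)=1+\frac4{\tau(C)+1}.$$
\end{theorem}

\begin{proof}
By \cite{Deb,Kon} we have $\eps(C)\geq2$, so $\sigma(C)\geq2$ by Proposition
\ref{upper}. Theorem \ref{diff} shows that $\theta.\Gamma\geq\sigma(C)\mult_0\Gamma$ for
the curves $\Gamma$ contained in $W:=C_2-C_2$.

By \eqref{poincare}, $W$ is a divisor and $eW\equiv6\theta$, where $e$ is the degree of
$\pi_2$ onto $W$. We compute its multiplicity at $0$ by pushing forward the Segre class
of $\pi_2^{-1}(0)$ (see \cite[Proposition 4.2 and Section 4.3]{Ful}). By Remark
\ref{fibre} this fibre is $C^{(2)}$, with normal bundle $T$. So \eqref{segre} gives
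$$e\mult_0W=\deg s_2=1+5+10=16.$$
For $\Gamma\not\subset W$ we obtain $6\,\theta.\Gamma\geq16\mult_0\Gamma$. As
$8/3>\sqrt5\geq\sigma(C)$, we have $\eps(C)\geq\sigma(C)$, and Proposition \ref{upper}
gives the equality.
\end{proof}

Together with Corollary \ref{tau} this yields

\begin{corollary}\label{cor5}
For a very general curve $C$ of genus $5$ we have $\eps(C)=\sqrt5$.
\end{corollary}

\begin{example}
Let $C$ be a trigonal curve of genus $5$. The pairs of points lying in one divisor of
the pencil form a curve $G\equiv3f-\Delta$. Either $G$ is irreducible, or it has two
components, exchanged by the symmetry of $C\times C$. We have $f.G=4$ and
$\Delta.G=14$. So the class $\frac72f-\Delta\equiv G+\frac12f$ has degree zero on each
component of $G$, and is nef. Hence $\tau(C)=5/2$ and $\eps(C)=15/7$.
\end{example}

\section{Jacobians of genus six}\label{ssix}

In this section $C$ is a very general curve of genus $6$ with canonical class $K$. We
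write line bundles on $C$ additively. We use the following properties of $C$: it has no
pencil of degree at most $3$, the set $W^1_4$ of pencils of degree $4$ is finite,
$\End(J)=\Z$, and $\tau(C)=\sqrt6$.

Now $C_2-C_2$ has codimension $2$, so the proof of Theorem \ref{thm5} does not apply.
We give two other estimates, and then show that every curve outside $C_2-C_2$ is
covered by one of them. For $0\neq\alpha\in J$ we have $h^0(K+\alpha)=5$ and
$h^0(2K+2\alpha)=15$.

\begin{definition}
A point $0\neq\alpha\in J$ is \textit{quadratic} if the map
$$\Sym^2H^0(K+\alpha)\to H^0(2K+2\alpha)$$
is not an isomorphism, that is, if the image of $C$ in $\proj^4$ under $|K+\alpha|$ lies
on a quadric.
\end{definition}

\begin{proposition}\label{noquadric}
If the general point of an irreducible curve $\Gamma\subset J$ is not quadratic, then
$\theta.\Gamma\geq3\mult_0\Gamma$.
\end{proposition}

\begin{proof}
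Let $\gamma:B\to\Gamma$ be the normalization, $h:=h(\gamma)$, $\mu:=\mu(\gamma)$. Let
$\LL$ be the line bundle on $C\times B$ which induces $\gamma$ and is trivial on a fixed
curve $\{p\}\times B$. Let $q:C\times B\to B$ be the projection, and put
$\EE_n:=q_*\big((K\otimes\LL)^{\otimes n}\big)$. By the Grothendieck--Riemann--Roch theorem
and \eqref{square},
$$\deg\EE_n-\operatorname{length}R^1q_*\big((K\otimes\LL)^{\otimes n}\big)
=\tfrac12n^2\LL^2=-n^2h,\qquad n=1,2.$$
For $n=2$ the sheaf $R^1q_*$ vanishes. For $n=1$ it has length at least $\mu$, because
it commutes with base change and $\LL$ is trivial on $C\times\gamma^{-1}(0)$. The map
$\Sym^2\EE_1\to\EE_2$ is generically an isomorphism and $\EE_1$ has rank $5$. Hence
$6(\mu-h)\leq\deg\Sym^2\EE_1\leq-4h$, that is $h\geq3\mu$.
\end{proof}

\begin{proposition}\label{finitefibre}
If an irreducible curve $\Gamma\subset J$ contains a point $\alpha\neq0$ such that
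$\pi_3^{-1}(\alpha)$ is finite, then
$$\theta.\Gamma\geq\Big(2+\frac{\sqrt6}5\Big)\mult_0\Gamma.$$
\end{proposition}

\begin{proof}
Put $Y:=C^{(3)}\times C^{(3)}$. Let $\widetilde J$ be the blowing-up of $J$ in $0$, and
$\widetilde Y$ the blowing-up of $Y$ along the diagonal, with exceptional divisors $E$
and $E_Y$. By Remark \ref{fibre}, $\pi_3$ lifts to a morphism
$\pi:\widetilde Y\to\widetilde J$ with $\pi^*E=E_Y$. By \eqref{poincare} it has degree
$20$, so $\pi_*E_Y=20E$.

Let $\eta_1,\eta_2$ be the pull-backs of $\eta$ from the two factors. By
\eqref{poincare}, $\pi_*\eta_i=10\theta-kE$ for some $k$. We have $E^6=-1$, so the
projection formula, \cite[Corollary 4.2.2]{Ful} and \eqref{segre} give
$$k=\eta_i.E_Y^5=\deg(\eta\,s_2)=1+6+15=22.$$

Let $R\subset Y$ be the irreducible divisor of pairs $(D,D')$ having a common point. It
has multiplicity $3$ along the diagonal, so its pull-back to $\widetilde Y$ is
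$\widetilde R+3E_Y$. Its image in $J$ is $C_2-C_2$, so $\pi_*\widetilde R=0$. The class
$$N:=3(\sqrt6+1)(\eta_1+\eta_2)-R$$
is nef on $Y$. Indeed, on $C^3\times C^3$ it becomes the sum of the pull-backs of
$(\sqrt6+1)f-\Delta$ by the nine projections $(x_i,y_l)$. Regarding $N$ as a class on
$\widetilde Y$ we get
$$\pi_*N=3(\sqrt6+1)(20\theta-44E)-60E
=60(\sqrt6+1)\Big(\theta-\Big(2+\frac{\sqrt6}5\Big)E\Big).$$

The class $N$ is a limit of ample rational classes on $\widetilde Y$. Each of them is
represented by an effective $\Q$-divisor avoiding the finite set $\pi^{-1}(\alpha)$. The
push-forward of such a divisor avoids $\alpha$, so it has non-negative degree on the
proper transform of $\Gamma$. The same is then true for $\pi_*N$.
\end{proof}

\begin{proposition}\label{trisecants}
Let $\alpha\in J\setminus(C_2-C_2)$. If both $\alpha$ and $-\alpha$ are quadratic, then
$\pi_3^{-1}(\alpha)$ is finite.
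\end{proposition}

\begin{proof}
First we observe that
\begin{equation}\label{pencils}
\alpha\notin W^1_4-W^1_4.
\end{equation}
Indeed, two pencils $P,P'\in W^1_4$ define a map $C\to\proj^1\times\proj^1$. It is not
an embedding, since a smooth curve of type $(4,4)$ has genus $9$. So some effective
divisor of degree $2$ is contained both in a member of $P$ and in a member of $P'$, and
$P-P'\in C_2-C_2$.

Suppose that $\pi_3^{-1}(\alpha)$ contains an irreducible curve, with normalization $B$.
Write its points as $(D_s,D'_s)$, $s\in B$, and let $D,D'\subset C\times B$ be the
corresponding divisors. Each of $D_s$, $D'_s$ determines the other. Hence both move,
and $s\mapsto\OO(D_s)$ is birational onto a curve $F\subset\Pic^3(C)$.

As $\alpha\notin C_2-C_2$, the divisors $D$ and $D'$ are disjoint. Each of them maps
onto $C$, so neither the $D_s$ nor the $D'_s$ have a fixed point. Let $\xi,\xi'$ be the
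degrees of $D,D'$ over $C$. Numerically, $D-D'$ is $\xi-\xi'$ times a fibre
$C\times\{s\}$. By \eqref{square},
\begin{equation}\label{disjoint}
0=D.D'=D^2-3(\xi-\xi')=3(\xi+\xi')-2\,\theta.F.
\end{equation}

\textit{Step 1. We have $\xi\leq4$.}
Put $L:=K+\alpha$. By Riemann--Roch,
$$h^0(L-G)=5-\deg G+h^0(G-\alpha)$$
for every divisor $G$. So $L$ embeds $C$ in $\proj^4$, and each $D_s$ spans a line. All
these lines lie on the quadric $Q\supset C$. If an effective divisor $G$ of degree $4$
spans a line, then $G-\alpha\in W^1_4$. By \eqref{pencils} such a $G$ does not move in a
pencil, so there are only finitely many of them.

The general $D_s$ is reduced. For otherwise the general tangent line of $C$ lies on
$Q$. Let $v(z)$ be a local lifting of $C$ to $\C^5$. The polar form of $Q$ is a nonzero
section of $L\boxtimes L$, and it satisfies
$$Q\big(v(z),v(z')\big)=-\tfrac12Q\big(v(z')-v(z)\big)
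=-\tfrac12(z'-z)^2Q\big(\dot v(z)\big)+O\big((z'-z)^3\big).$$
So it vanishes to order at least $3$ along $\Delta$, and $10f-3\Delta$ is effective. But
the product of this class with the nef class $(\sqrt6+1)f-\Delta$ is $14\sqrt6-36<0$.

Consequently a general point $p\in C$ belongs to exactly $\xi$ of the divisors $D_s$.
They are reduced, say $p+u_i+v_i$, $i=1,\dots,\xi$, and they span distinct lines. So the
$2\xi$ points $u_i,v_i$ are distinct and different from $p$. The quadric $Q$ is smooth
at $p$. Its tangent hyperplane at $p$ contains these lines and the tangent line of $C$.
Hence it cuts on $C$ a divisor containing $2p+G_p$, where $G_p:=\sum_i(u_i+v_i)$. As
$\deg L=10$, we get $\xi\leq4$, and in case of equality $L\sim2p+G_p$.

\textit{Step 2. We have $\xi\neq4$.}
Suppose that $\xi=4$, and put $M:=L-p$ for a general $p$. The system $|M|$ is the
projection from $p$ to $\proj^3$, and it identifies $u_i$ with $v_i$. So the products of
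two sections of $M$ satisfy four linear conditions in $H^0(2M)$, each relating the
values at $u_i$ and $v_i$. These conditions are independent, because
$H^1(2M-G_p)=H^1(L)=0$. Since $h^0(2M)=13$, the image of the $10$-dimensional space
$\Sym^2H^0(M)$ has dimension at most $9$.

Thus the projected curve lies on a quadric, which is irreducible, as the curve is not
plane. Write its equation as $l_1l_4=l_2l_3$, with linear forms $l_i$. The functions
$l_1/l_2=l_3/l_4$ and $l_1/l_3$ are non-constant on $C$. The first one defines a pencil
$P_1$, and the second shows that $h^0(M-P_1)\geq2$. As $\deg M=9$, one of $P_1$, $M-P_1$
has degree at most $4$. So there is $P\in W^1_4$ with $h^0(L-P-p)\geq2$.

The same $P$ occurs for infinitely many $p$, hence $h^0(L-P)\geq3$. By Riemann--Roch
$P-\alpha\in W^1_4$, contrary to \eqref{pencils}.

\textit{Step 3. Conclusion.}
We have shown that $\xi\leq3$. Replacing $\alpha$ by $-\alpha$ we get $\xi'\leq3$, so
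$\theta.F\leq9$ by \eqref{disjoint}. The number $\theta.F$ is the trace, on the tangent
space of $J$, of an endomorphism of $J$ (see \cite[Section 11.6]{BL}). As $\End(J)=\Z$,
it is divisible by $6$. Hence $\theta.F=6$. Since $J$ is simple, $F$ generates it. By the
Matsusaka--Ran criterion \cite[Section 11.8]{BL}, an irreducible generating curve of
degree $\dim J$ is an Abel--Jacobi curve. By Torelli's theorem, $F=G+C$ with $\deg G=2$,
or $F=G-C$ with $\deg G=4$.

All points of $F$ and of $F-\alpha$ are classes of effective divisors. In the first case
Riemann--Roch shows that $G$ and $G-\alpha$ are effective, so $\alpha\in C_2-C_2$. In the
second case $G$ and $G-\alpha$ belong to $W^1_4$, contrary to \eqref{pencils}. Both cases
are impossible.
\end{proof}

\begin{theorem}\label{thm6}
For a very general curve $C$ of genus $6$ we have $\eps(C)=\sqrt6$.
\end{theorem}

\begin{proof}
By Proposition \ref{upper} it is enough to exclude an irreducible curve $\Gamma\subset J$
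with $\theta.\Gamma<\sqrt6\mult_0\Gamma$. By Corollary \ref{tau} and Theorem \ref{diff},
such a curve is not contained in $C_2-C_2$. Let $\alpha$ be its general point.
Proposition \ref{noquadric}, applied to $\Gamma$ and to $-\Gamma$, shows that $\alpha$
and $-\alpha$ are quadratic. By Proposition \ref{trisecants} the fibre
$\pi_3^{-1}(\alpha)$ is finite. This contradicts Proposition \ref{finitefibre}, because
$2+\sqrt6/5>\sqrt6$.
\end{proof}

\begin{thebibliography}{ACGH}

\bibitem[ACGH]{ACGH} E. Arbarello, M. Cornalba, P. Griffiths, J. Harris,
\textit{Geometry of algebraic curves, Vol. I}, Springer, 1985.

\bibitem[BPR]{BPR} M. Baker, S. Payne, J. Rabinoff, \textit{On the structure of
non-Archimedean analytic curves}, Contemp. Math. 605 (2013), 93--121.

\bibitem[Bas1]{Bas1} F. Bastianelli, \textit{Remarks on the nef cone on symmetric
products of curves}, Manuscripta Math. 130 (2009), 113--120.

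\bibitem[Bas2]{Bas2} F. Bastianelli, \textit{On symmetric products of curves}, Trans.
Amer. Math. Soc. 364 (2012), 2493--2519.

\bibitem[BS]{BS} Th. Bauer, T. Szemberg, \textit{Local positivity of principally
polarized abelian threefolds}, J. Reine Angew. Math. 531 (2001), 191--200.

\bibitem[BL]{BL} Ch. Birkenhake, H. Lange, \textit{Complex abelian varieties}, 2nd ed.,
Springer, 2004.

\bibitem[Bru]{Bru} J. Bruce, \textit{A tropical viewpoint on the Nagata--Biran--Szemberg
conjecture}, arXiv:2610.41931.

\bibitem[CK]{CK} C. Ciliberto, A. Kouvidakis, \textit{On the symmetric product of a curve
with general moduli}, Geom. Dedicata 78 (1999), 327--343.

\bibitem[Deb]{Deb} O. Debarre, \textit{Seshadri constants of abelian varieties}, The Fano
Conference, Univ. Torino, 2004, 379--394.

\bibitem[DJ]{DJ} M. Dumnicki, W. Jarnicki, \textit{New effective bounds on the dimension
of a linear system in $\proj^2$}, J. Symbolic Comput. 42 (2007), 621--635.

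\bibitem[Ful]{Ful} W. Fulton, \textit{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[Ito]{Ito} A. Ito, \textit{Nagata's conjecture and multipoint Seshadri constants
via Newton--Okounkov bodies}, arXiv:2612.12634.

\bibitem[Kon]{Kon} J. Kong, \textit{Seshadri constants on Jacobian of curves}, Trans.
Amer. Math. Soc. 355 (2003), 3175--3180.

\bibitem[Kou]{Kou} A. Kouvidakis, \textit{Divisors on symmetric products of curves},
Trans. Amer. Math. Soc. 337 (1993), 117--128.

\bibitem[LU]{LU} A. Laface, L. Ugaglia, \textit{Irrational Seshadri constants from
dihedral orbits}, arXiv:2609.26521.

\bibitem[Laz]{Laz} R. Lazarsfeld, \textit{Lengths of periods and Seshadri constants of
abelian varieties}, Math. Res. Lett. 3 (1996), 439--447.

\bibitem[OAI]{OAI} OpenAI, \textit{Nagata's conjecture for plane curves}, preprint, 2026,
github.com/openai/math.

\bibitem[Ros]{Ros} J. Ross, \textit{Seshadri constants on symmetric products of curves},
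Math. Res. Lett. 14 (2007), 63--75.

\bibitem[Ste]{Ste} A. Steffens, \textit{Remarks on Seshadri constants}, Math. Z. 227
(1998), 505--510.

\end{thebibliography}

\end{document}
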